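\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[square,comma]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\MST}{\mathrm{MST}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\Pscr}{\mathcal{P}}
\newcommand{\Lscr}{\mathcal{L}}

\title{\bf\boldmath Better Tours and $s$-$t$-Tours by Detaching and Grouping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the metric TSP one wants a shortest round trip through a finite metric space; in the
$s$-$t$-path TSP the trip has two prescribed ends. We lower the approximation ratio for both
problems from about $\frac32-10^{-34}$ to $1.4996$. The algorithm is deterministic, and it uses
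neither maximum entropy distributions nor the structure of near-minimum cuts.
It rests on a dichotomy for points of the subtour polytope. Either many edges of a cheap spanning
tree can be deleted, because parity correction will usually restore connectivity, or the point
splits at every cost scale into groups of bounded size with little weight between them.
In the second case dynamic programming applies.

\medskip\noindent
{\bf keywords:} traveling salesman problem, $s$-$t$-path TSP, approximation algorithm,
parity correction, dynamic programming
\end{abstract}

\section{Introduction}

An instance of the metric traveling salesman problem (TSP) is a set $V$ of $n$ cities with a
metric $c$. The task is to find a \emph{tour}, i.e., a Hamiltonian circuit on $V$, of minimum
cost. In the $s$-$t$-path TSP one asks instead for a cheapest Hamiltonian path between two given
cities $s$ and $t$. Both problems are NP-hard.

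The algorithm of \citet{Chr76} and \citet{Ser78} takes a minimum spanning tree and adds a
cheapest edge set that makes all degrees even. This second step is called \emph{parity
correction}. The approximation ratio is $\frac32$. Fifty years later, the best published
guarantee for general metrics differs from this number only in the 34th decimal place.

\subsection{Previous Work}

For the $s$-$t$-path TSP, the ratio $\frac53$ of \citet{Hoo91} was improved by \citet{AKS15},
\citet{Seb13}, and \citet{Vyg16}. \citet{GV18} reached $1.566$ by means of a structure theorem
for LP solutions. \citet{SZ19} used that structure to delete tree edges before parity correction
and obtained $\frac32+\frac1{34}$. Dynamic programming then led to $\frac32+\eta$ for every
$\eta>0$ (\citet{TV19}) and to $\frac32$ (\citet{Zen19}). Since the following theorem, progress
on the path version has been a question about the TSP itself.

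\begin{theorem}[\citet{TVZ22}]\label{thm:tvz}
If the metric TSP has an $\alpha$-approximation algorithm, then the $s$-$t$-path TSP has an
$(\alpha+\eta)$-approximation algorithm for every fixed $\eta>0$.
\end{theorem}

For the metric TSP, \citet{KKO21} proved the ratio $\frac32-10^{-36}$ by sampling the tree from
a maximum entropy distribution. Their algorithm was derandomized by \citet{KKO23}, and
\citet{GKL24} improved the bound to $\frac32-10^{-34}$. Much larger gains are known for the
metrics of unweighted graphs; see \citet{MS16}, \citet{SV14}, and \citet{GST26}.

We will obtain the ratio $1.4996$ for all metrics, by a different route.

\subsection{Notation and Preliminaries}

Let $E$ be the edge set of the complete graph on $V$. We may assume that $n\ge3$ and that all
edge costs are positive integers; the least one is $c_{\min}$. For $U\subseteq V$, the edges
inside $U$ form $E[U]$, and the edges leaving $U$ form $\delta(U)$. For $x\in\mathbb R^E$ and
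$F\subseteq E$ let $x(F):=\sum_{e\in F}x_e$, $c(x;F):=\sum_{e\in F}c(e)x_e$, and $c(x):=c(x;E)$.
The same notation is used for other cost functions. Sums of edge sets are multisets, $\chi^F$ is
the incidence vector of $F$, and two parallel edges form a circuit.

We fix an optimum tour $O$, of cost $\OPT$, and write $\MST$ for the minimum cost of a spanning
tree. The \emph{subtour polytope} is
\[
P:=\bigl\{x\in\mathbb R^E_{\ge0}:\ x(\delta(v))=2\ (v\in V),\ \
x(\delta(U))\ge2\ (\emptyset\ne U\subsetneq V)\bigr\}.
\]
It contains $\chi^O$, it has a polynomial-time separation algorithm, and $\MST\le c(x)$ for all
$x\in P$.

Let $\odd(F)$ be the set of vertices of odd degree in $F$. A \emph{$T$-join} is an edge set $J$
with $\odd(J)=T$. By \citet{EJ73}, a cheapest $T$-join for nonnegative costs can be found in
polynomial time, and it costs no more than any vector $y\ge0$ that satisfies $y(\delta(U))\ge1$
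whenever $|U\cap T|$ is odd. In particular one may take $y=\frac12x$ for any $x\in P$
(\citet{Wol80}). A connected spanning multigraph with even degrees can be shortcut to a tour at no
extra cost. Thus Christofides' tour costs at most $\MST+\frac12\OPT$.

We also use the following variant of an argument of \citet{MMP90}.

\begin{lemma}\label{lem:cover}
Let $S$ be a spanning tree and $F$ a multiset of edges such that every edge of $S$ lies on a
circuit of $S+F$. Then parity correction of $S$ yields a tour of cost at most
$\frac23(2c(S)+c(F))$.
\end{lemma}

\begin{proof}
If $|U\cap\odd(S)|$ is odd, then so is $|S\cap\delta(U)|$. Hence $\delta(U)$ contains three edges
of $S$, or an edge of $S$ and an edge of $F$. Take $y=\frac13\chi^S+\frac23\chi^F$.
\end{proof}

\subsection{Clusters and Slack}

Let $\rho:=\frac{17}{16}$ and $\epsilon:=1-\frac1\rho=\frac1{17}$. Fix a number
$\theta_0\in[c_{\min}/\rho,\,c_{\min})$, to be chosen in Section~\ref{sec:ratio}, and let
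$\theta_i:=\rho^i\theta_0$. An edge $e$ has \emph{level} $i$ if $\theta_{i-1}<c(e)\le\theta_i$.
Its rounded cost is then $\hat c(e):=\theta_i$. The rounding error $r(e):=\hat c(e)-c(e)$ lies
between $0$ and $\epsilon\hat c(e)$.

Let $\Pscr_i$ be the partition of $V$ into the connected components formed by the edges of level
at most $i$. A \emph{cluster} of level $i\ge1$ is a set $W\in\Pscr_i\setminus\Pscr_{i-1}$, and we
write $\theta_W:=\theta_i$. The \emph{parts} of $W$ are the $m_W\ge2$ members of $\Pscr_{i-1}$
contained in $W$. Each part is a singleton or a cluster of lower level. Let $E_W$ be the set of
edges of level $i$ that join different parts of $W$. These edges define a connected simple graph
$N_W$ whose vertices are the parts. The edges in no set $E_W$ are called \emph{irregular} and
form the set $I$. By Kruskal's algorithm, a minimum spanning tree consists of $m_W-1$ edges from
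each $E_W$. So its rounded cost is
\[
M:=\sum_W\theta_W(m_W-1).
\]

The \emph{slack} of $x\in P$ is $\sigma(x):=(\hat c(x)-M)/\epsilon$. It is an affine function of
$x$. The \emph{excess} of a part $p$ is $\ex(p):=x(\delta(p))-2\ge0$. Functions on parts are
extended to sets of parts by summation. With $p$ ranging over the parts of $W$, let
\[
\ex_W:=\sum_p\ex(p)\qquad\text{and}\qquad \out_W:=\sum_p x(\delta(p)\setminus E_W).
\]

\begin{lemma}\label{lem:slack}
For every $x\in P$,
\begin{align}
\tfrac12\sum_W\theta_W\ex_W+\hat c(x;I)+\theta_V&\le\sigma(x),\label{eq:ex}\\
\sum_W\theta_W\max\{0,\out_W-2\}&\le2\sigma(x).\label{eq:out}
\end{align}
\end{lemma}

\begin{proof}
A minimum spanning tree has $|\Pscr_{i-1}|-1$ edges of level at least $i$. Let $\sigma_i$ be the
$x$-weight of all edges of level at least $i$, minus this number. Since $x(E)=n$ and
$\theta_i-\theta_{i-1}=\epsilon\theta_i$, we have $\sigma(x)\ge\sum_{i\ge1}\theta_i\sigma_i$.
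Let $\lambda_i$ be the weight of the edges of level at least $i$ that lie inside members of
$\Pscr_{i-1}$. Then $\sigma_i=\lambda_i$ if $\Pscr_{i-1}=\{V\}$, and otherwise
\[
\sigma_i=1+\lambda_i+\tfrac12\sum_{p\in\Pscr_{i-1}}\bigl(x(\delta(p))-2\bigr).
\]
The irregular edges of level $i$ are counted in $\lambda_i$, which gives \eqref{eq:ex}.
If $W$ has level $i$, then $\out_W$ is at most $x(\delta(W))$ plus twice the weight of the edges
of level greater than $i$ in $E[W]$. So the clusters of level $i$ contribute at most
$2\theta_i\sigma_{i+1}$ to the left-hand side of \eqref{eq:out}.
\end{proof}

\subsection{Deleting a Tree Edge}

Consider a spanning tree with a leaf $u$ whose neighbor $v$ has degree two. Delete the other tree
edge $e$ at $v$. Now $v$ has odd degree, so parity correction must add an edge at $v$. Unless
this edge is $\{u,v\}$, the result is connected again. Otherwise we add two copies of $e$. If the
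join is bounded by $\frac12x$, this repair costs at most $x_{\{u,v\}}c(e)$, and we gain
$(1-x_{\{u,v\}})c(e)$.

Deleting tree edges and including the price of reconnection in the cost of the join is an idea
of \citet{SZ19}, who applied it to narrow $s$-$t$-cuts. For unweighted graphs, edges were removed
earlier by \citet{MS16}. Here the deletion is justified by the parity of $\delta(v)$ alone.
It therefore works without narrow cuts, and also when $u$ and $v$ are parts of a cluster.

\subsection{Our Contribution}

We show that either such deletions gain a lot, or $x$ falls apart into pieces of bounded size.
Let $k:=10^9$. A \emph{grouping} partitions the parts of each cluster $W$ into \emph{groups},
each of which has at most $k$ parts and is connected in $N_W$. Its \emph{crossing edges} are the
edges of the sets $E_W$ that join different groups of $W$. Our structure theorem reads as follows.

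\begin{theorem}\label{thm:structure}
Given $x\in P$, one can compute in polynomial time a tour $H$, a grouping with crossing edges
$Z$, and a number $\Gamma\ge0$ such that
\begin{align}
c(H)&\le\tfrac32c(x)-\tfrac8{17}\Gamma+\tfrac1{17}\sigma(x),\label{eq:tour}\\
\hat c(x;Z)&\le31\,\Gamma+8\,\sigma(x)+\tfrac1{1000}c(x).\label{eq:cross}
\end{align}
\end{theorem}

Suppose for a moment that we could apply this to $x=\chi^O$. If the slack is large, then
Christofides' tour is good. If $\Gamma$ is large, then $H$ is good. In the remaining case $O$
spends little on crossing edges, and a dynamic program finds a tour of cost close to
$\frac43\OPT$. The ellipsoid method will supply a substitute for the unknown vector $\chi^O$.

\begin{theorem}\label{thm:main}
The metric TSP and the $s$-$t$-path TSP have deterministic polynomial-time
$1.4996$-approximation algorithms.
\end{theorem}

Section~\ref{sec:structure} contains the proof of Theorem~\ref{thm:structure}.
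Section~\ref{sec:ratio} derives Theorem~\ref{thm:main}, using a lemma on the dynamic program
whose proof is postponed to Section~\ref{sec:dp}.

\section{Proof of the Structure Theorem}\label{sec:structure}

We will detach parts greedily as long as this gains enough. Lemma~\ref{lem:tour} turns the result
into a tour, and Lemma~\ref{lem:partition} splits what remains into groups. For disjoint sets
$A,B$ of parts of a cluster $W$, let $x(A,B)$ be the weight of the edges of $E_W$ between them.
We identify a set of parts with the subgraph of $N_W$ that it induces.

Start with $F=\emptyset$ and process the clusters in order of non-increasing level. For the
current cluster $W$ we maintain disjoint connected \emph{active sets} of parts. Initially there
is one, consisting of all parts of $W$. The \emph{load} of a part $p$ in an active set $R$ is
\[
\ell(p):=x(\delta(p))-x(p,R-p).
\]
So the initial loads sum to $\out_W$.

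Let $R$ be active and $v\in R$ such that $R-v$ is connected. A neighbor $u$ of $v$ in $R$ is
\emph{outer} if all other neighbors of $v$ in $R$ lie in a single component $A$ of $R-u-v$.
The pair $(v,u)$ is \emph{admissible} if $u$ is outer and
\[
g:=1-\ell(v)-x(u,v)\ \ge\ \max\{\tfrac15,\ell(v)\}.
\]
In this case $x(v,A)=1+g+\ex(v)>1$. While there is an admissible pair, we perform the following
\emph{move}. All edges are chosen from $E_W$.
\begin{enumerate}
\item If $|F\cap\delta(v)|$ is odd, let $U:=\{v\}$. Otherwise let $U:=\{u,v\}$, add to $F$ a
cheapest edge between $u$ and $v$, and add a cheapest edge from $u$ to each component of $R-U$
other than $A$. The latter edges exist because $R-v$ is connected.
\item Reserve a cheapest edge between $U$ and $A$, without adding it to $F$.
\item Replace the active set $R$ by the components of $R-U$.
\end{enumerate}
When no admissible pair is left, the active sets are called \emph{final}. For each final set we
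add to $F$ a cheapest spanning tree on its parts, using edges of $E_W$.

For a move $\mu$ in the cluster $W$, let $g_\mu$ be its value of $g$, let $e_\mu$ be its reserved
edge, and let $\theta_\mu:=\theta_W$. We set $\Gamma:=\sum_\mu\theta_\mu g_\mu$.

\begin{lemma}\label{lem:move}
In every move, the weight $b:=x(U,R-U)$ satisfies
\[
b\le13g+\ex(U),\qquad b-\ell(v)\le12g+\ex(U),\qquad b-(1-g)\le9g+\ex(U).
\]
\end{lemma}

\begin{proof}
If $U=\{u,v\}$, then $b\le(1+g)+(2-x(u,v))+\ex(U)=2+2g+\ell(v)+\ex(U)$. If $U=\{v\}$, then even
$b\le2+\ex(U)$. Now use $1\le5g$ and $\ell(v)\le g$.
\end{proof}

\begin{lemma}\label{lem:tour}
A tour $H$ satisfying \eqref{eq:tour} can be found in polynomial time.
\end{lemma}

\begin{proof}
For a move $\mu$, let $C_\mu$ be $\delta(v)$ without the edges of $E_W$ between $v$ and $A$.
Then $x(C_\mu)=1-g_\mu$. Let $J$ be a cheapest $\odd(F)$-join for the costs
\[
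c'(f):=c(f)+2\sum_{\mu:\,f\in C_\mu}c(e_\mu).
\]
To $F+J$ add two copies of $e_\mu$ for each move with $J\cap C_\mu\ne\emptyset$. The resulting
multigraph $G$ has even degrees.

We claim that the cities of every set that was ever active induce a connected subgraph of $G$.
We use induction on the level and, within a cluster, backward induction over the moves. So we may
assume that every part is connected, and the claim is then clear for final sets. Consider a move
$\mu$ on $R$. After it, $|F\cap\delta(v)|$ is odd, and no edge of $\delta(v)$ is added to $F$
later. Hence $J$ contains an edge of $\delta(v)$. Either this edge joins $v$ to $A$, or $G$
contains $e_\mu$. Together with the edges from Step~1, this connects $U$ and all components of
$R-U$. The claim follows, and $G$ is connected.

Shortcutting $G$ gives a tour $H$ with
\[
c(H)\le c(F)+c'(J)\le c(F)+\tfrac12c'(x)=c(F)+\sum_\mu(1-g_\mu)c(e_\mu)+\tfrac12c(x).
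\]
The set $F$ and the reserved edges together have exactly $m_W-1$ edges in each $E_W$. Hence
$\hat c(F)+\sum_\mu\theta_\mu=M=c(x)+r(x)-\epsilon\sigma(x)$, and we get
\begin{equation}\label{eq:loss}
c(H)\le\tfrac32c(x)-\Gamma-\epsilon\sigma(x)
+\Bigl[\,r(x)-r(F)-\sum_\mu(1-g_\mu)r(e_\mu)\Bigr].
\end{equation}
We bound the bracket by considering three kinds of edges. Note that within $E_W$, cheaper edges
have larger $r$.

\smallskip\noindent
{\bf Irregular edges.} These contribute at most $\epsilon\hat c(x;I)$.

\smallskip\noindent
{\bf Edges removed by a move.} These are the edges of $E_W$ inside $R$ with an end in $U$.
If $U=\{u,v\}$, then the edges between $u$ and $v$ have weight at most $1$, and their contribution
is cancelled by the cheapest of them, which is in $F$. The other edges have weight $b$. At least
$1-g$ of this weight lies between $U$ and $A$, and that much is cancelled by $(1-g)r(e_\mu)$.
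By Lemma~\ref{lem:move}, at most $\epsilon\theta_W(9g+\ex(U))$ remains.

\smallskip\noindent
{\bf Edges of $E_W$ inside a final set $R$.} For $t\in[0,\epsilon\theta_W]$, let $Q\subseteq R$
be a component formed by the edges with $r>t$. The tree chosen on $R$ has $|Q|-1$ such edges
in $Q$. Unless $Q$ covers all cities, the cut around $Q$ has weight at least $2$, so the edges
between the parts in $Q$ have weight at most $|Q|-1+\frac12\ex(Q)$. If $Q$ covers all cities, this
bound increases by $1$. Integrating over $t$, the contribution is at most
$\frac12\epsilon\theta_W\ex(R)$, plus $\epsilon\theta_V$ if $R$ covers all cities.

\smallskip
Every part belongs to exactly one set $U$ or final set. By \eqref{eq:ex}, the bracket is therefore
at most $9\epsilon\Gamma+2\epsilon\sigma(x)$. With $\epsilon=\frac1{17}$, \eqref{eq:loss} yields
\eqref{eq:tour}.
\end{proof}

We turn to the final sets, for which we need the decomposition of \citet{Tut66}. Every
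2-connected graph $Q$ has a tree-decomposition in which adjacent bags share exactly two vertices
and every torso is 3-connected or a circuit. Here the \emph{torso} of a bag is the subgraph
induced by the bag, with an edge added on each pair shared with an adjacent bag. The decomposition
can be found in polynomial time (\citet{HT73}). After deleting a bag from $Q$, each component is
\emph{attached to} a shared pair, meaning that this pair is its neighborhood, and every shared
pair of the bag has a component attached to it.

For an edge $vw$ of a torso, let the \emph{direction} $D(v,w)$ consist of $w$ and all components
attached to $\{v,w\}$. The directions at $v$ partition the neighbors of $v$ in $Q$, and each
contains at least one of them.

\begin{lemma}\label{lem:direction}
Let $R$ be a final set, $Q$ a 2-connected block of $R$, and $K$ a 3-connected torso of $Q$.
Let $v$ be a vertex of $K$ that is not a cut vertex of $R$, and let $m$ be the minimum of
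$x(v,D(v,w))$ over the edges $vw$ of $K$. Then
\[
\tfrac12\bigl(x(v,R-v)-2m\bigr)\le\tfrac32\ell(v)+\ex(v).
\]
\end{lemma}

\begin{proof}
Let $D=D(v,w)$ attain the minimum. Since $K-v-w$ is connected, so is $Q-v-D$. Among the neighbors
of $v$ in $D$, let $u$ be one that is farthest from $Q-v-D$ in the connected graph $Q-v$. Every
other neighbor of $v$ lies in $Q-v-D$ or has a shortest path to it that avoids $u$. So $u$ is
outer, and $x(u,v)\le m$.

Let $h:=1-\ell(v)-m$. As $(v,u)$ is not admissible, we have $h<\ell(v)$ or $h<\frac15$.
There are at least three directions at $v$, so $3m\le2+\ex(v)-\ell(v)$, which means
$1\le3h+2\ell(v)+\ex(v)$. In both cases we conclude that $2h\le2\ell(v)+\ex(v)$. Finally,
$x(v,R-v)-2m=2h+\ell(v)+\ex(v)$.
\end{proof}

\begin{lemma}\label{lem:partition}
Every final set $R$ can be partitioned in polynomial time into connected sets of at most $k$
parts such that the edges of $E_W$ between these sets have weight at most
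\[
\tfrac32\ell(R)+2\,\ex(R)+0.000421\,|R|.
\]
\end{lemma}

\begin{proof}
Let $k_0:=10^4$, and call a block of $R$ \emph{large} if it has more than $k_0$ vertices. There are
at most $|R|/k_0$ large blocks. We delete edges in three steps.

\smallskip\noindent
{\bf Step 1: cut vertices.} In every large block, delete all edges incident to cut vertices
of $R$. Let $z$ be a cut vertex that lies in a large block.

Suppose first that $R-z$ has a component $D$ such that $D+z$ contains no large block. The cut
around $D$ gives $\ell(D)+x(z,D)\ge2$, so the weight deleted at $z$ is at most $\ell(D)+\ex(z)$.
The set $D$ is a component of the graph obtained from $R$ by removing the vertices of all large
blocks, and $z$ is its only neighbor. So the sets $D$ for different $z$ are disjoint, and they
avoid the large blocks.

At any other $z$ we delete weight at most $2+\ex(z)$. To count these vertices, root the block tree
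at a large block. Then $z$ is the parent of a large block, or it is the first vertex on the path
down to some large block from the nearest large block above it. So there are at most
$2|R|/k_0$ of them.

\smallskip\noindent
{\bf Step 2: torsos.} Root the Tutte decomposition of each large block. For each 3-connected torso
$K$, let $K^-$ arise by removing the cut vertices of $R$ and the pair shared with the parent bag,
if any. The graphs $K^-$ are pairwise vertex-disjoint. To \emph{sever} an edge $vw$ of $K^-$ at $v$
means to delete from $R$ all edges between $v$ and $D(v,w)$.

We dismantle a copy of $K^-$, always applying the first possible rule:
\begin{itemize}
\item Remove an edge at a vertex of degree one.
\item Remove the edges of a circuit that has at most one vertex of degree greater than two.
\item Take a path whose inner vertices have degree two and whose ends $v\ne v'$ have degree at
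least three. Let $vw$ and $v'w'$ be its end edges. Sever $vw$ at $v$ or $v'w'$ at $v'$, whichever
has the lighter direction. Charge $\frac12x(v,D(v,w))$ to $v$ and $\frac12x(v',D(v',w'))$ to $v'$.
Remove the edges of the path.
\end{itemize}
Some rule applies as long as the copy has an edge. The charges cover the deleted weight. A vertex
is never charged for its last two edges, so by Lemma~\ref{lem:direction} the total charge of $v$ is
at most $\frac32\ell(v)+\ex(v)$. Read backwards, the process builds the unsevered edges of $K^-$
by attaching paths and circuits at single vertices. So these edges form a graph of treewidth at
most $2$.

\smallskip\noindent
{\bf Claim:} What remains of a large block has treewidth at most $4$.

\smallskip
For a bag $B$, let $G_B$ be the remaining graph on the union of $B$ and the bags below it, plus
an edge on the pair that $B$ shares with its parent. We show by induction that $G_B$ has treewidth
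at most $4$. Let $K'$ be the graph on $B$ formed by this extra edge and the torso edges that are
neither severed nor incident to a cut vertex of $R$. Without the parent pair, $K'$ has treewidth at
most $2$, so $K'$ has treewidth at most $4$. Let $B'$ be a child of $B$, sharing the pair $\{a,b\}$.
If $ab$ is in $K'$, glue $G_{B'}$ to $K'$ along this edge. Otherwise one of the two vertices, say
$a$, has lost all its edges of $R$ within $G_{B'}$, and we glue $G_{B'}-a$ to $K'$ at $b$. Gluing
along cliques does not increase the treewidth, and the result contains $G_B$. The Claim is proved.

\smallskip\noindent
{\bf Step 3: separators.} The remainder of $R$ now has treewidth at most $k_0$. Compute a rooted
tree-decomposition of this width (\citet{Bod96}). While more than $k$ vertices are left, take a
lowest bag whose subtree contains more than $k$ of them, delete all edges at the vertices of this
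bag, and set the vertices of the subtree aside. In the end every component has at most $k$
vertices. We have isolated at most $(k_0+1)|R|/k$ vertices $p$, each at a cost of at most
$2+\ex(p)$.

\smallskip
The components form the partition. Steps 1 and 2 use the loads and excesses of disjoint sets of
vertices. So the total deleted weight is at most
$\frac32\ell(R)+2\,\ex(R)+\bigl(\frac4{k_0}+\frac{2(k_0+1)}k\bigr)|R|$.
\end{proof}

It remains to define the grouping and to verify \eqref{eq:cross}. If $m_W\le k$, then all parts
of $W$ form one group. Otherwise the groups are the sets $U$ of the moves and the sets given by
Lemma~\ref{lem:partition}.

Consider the latter case, and let $g_W$ be the sum of $g_\mu$ over the moves in $W$. A move creates
crossing edges of weight $b$, and it raises the total load of the active parts by at most
$b-\ell(v)$. By Lemma~\ref{lem:move},
\[
b+\tfrac32(b-\ell(v))\le31g+\tfrac52\ex(U).
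\]
The initial total load is $\out_W$. Hence Lemma~\ref{lem:partition} and $m_W>k$ give
\begin{align*}
x(Z\cap E_W)&\le31g_W+\tfrac52\ex_W+\tfrac32\out_W+0.000421\,m_W\\
&\le31g_W+\tfrac52\ex_W+\tfrac32\max\{0,\out_W-2\}+0.00043\,m_W.
\end{align*}
Multiply by $\theta_W$ and sum over the clusters. By Lemma~\ref{lem:slack}, the second and third
terms contribute at most $5\sigma(x)$ and $3\sigma(x)$. Moreover,
$\sum_W\theta_Wm_W\le2M\le2\rho\,c(x)$ and $0.00043\cdot2\rho<0.001$. This proves
\eqref{eq:cross} and thus Theorem~\ref{thm:structure}.

\section{Analysis of the Approximation Ratio}\label{sec:ratio}

Write $\sigma^*:=\sigma(\chi^O)$. The next lemma says that a grouping is useful if the optimum
tour spends little on its crossing edges. We prove it in Section~\ref{sec:dp}.

\begin{lemma}\label{lem:dp}
Given a grouping with crossing edges $Z$, one can compute in polynomial time a tour of cost at most
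\[
\tfrac43\OPT+\tfrac43\hat c(O\cap Z)+2.03\,\sigma^*.
\]
\end{lemma}

Theorem~\ref{thm:structure} bounds the weight of $Z$ under $x$, not under $\chi^O$. We close this
gap by a round-or-cut argument in the spirit of \citet{CFLP00}. Let $H_x$ and $Z_x$ denote the
output of Theorem~\ref{thm:structure} for $x$.

\begin{lemma}\label{lem:ellipsoid}
In polynomial time one can compute a list of points of $P$ that contains a point $x$ with
\[
\tfrac43\hat c(O\cap Z_x)+88\,c(H_x)<132.002\,\OPT+15.85\,\sigma^*.
\]
\end{lemma}

\begin{proof}
With each rational $x\in P$ we associate the following linear inequality in $y$:
\begin{equation}\label{eq:cut}
\tfrac43\hat c(y;Z_x)+88\,c(H_x)\ \ge\ 132.002\,c(y)+15.85\,\sigma(y).
\end{equation}
It is violated by $y=x$. To see this, add $88$ times \eqref{eq:tour} to $\frac43$ times
\eqref{eq:cross}, and note that $\frac43\cdot31<88\cdot\frac8{17}$, that
$\frac{32}3+\frac{88}{17}<15.85$, and that $\frac4{3000}<0.002$.

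The inequality depends on $x$ only through two edge sets. So there are finitely many such
inequalities, all of polynomial encoding length. Together with the constraints of $P$ they define
a rational polytope without rational points, i.e., the empty set. We have a polynomial-time
separation oracle for this system: given $x$, return a violated constraint of $P$ if there is one,
and \eqref{eq:cut} otherwise. The ellipsoid method (\citet{GLS88}, Chapter~6) stops after
polynomially many calls, and the inequalities returned by then have no common solution. As
$\chi^O\in P$, the vector $\chi^O$ violates one of the returned inequalities \eqref{eq:cut}.
We list the queried points that lie in $P$.
\end{proof}

Next we choose $\theta_0$. Call a value in $[c_{\min}/\rho,\,c_{\min})$ a \emph{candidate} if
one of the resulting numbers $\theta_i$ equals an edge cost. There are at most $|E|$ candidates,
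and $c_{\min}/\rho$ is one of them.

\begin{lemma}\label{lem:shift}
For some candidate we have $\sigma^*\le17.54\,(\OPT-\MST)$.
\end{lemma}

\begin{proof}
Let $\theta_0=c_{\min}\rho^{-t}$ with $t$ uniformly distributed in $(0,1]$. For each edge,
$\log_\rho(\hat c(e)/c(e))$ is then uniform in $[0,1)$, so the expectation of $\hat c(e)$ is
$\frac{\rho-1}{\ln\rho}c(e)$. Since $M$ is the rounded cost of a fixed minimum spanning tree, the
expectation of $\sigma^*$ is $\frac\rho{\ln\rho}(\OPT-\MST)$, and $\frac\rho{\ln\rho}<17.54$.
So some $\theta_0$ satisfies the bound. Decreasing it to the nearest candidate changes no level
and only scales $\sigma^*$ down.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm first computes Christofides' tour $H_0$. Then, for each candidate $\theta_0$ and
each $x$ in the list of Lemma~\ref{lem:ellipsoid}, it computes $H_x$ and the tour $H'_x$ that
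Lemma~\ref{lem:dp} yields for the grouping of $x$. It returns the cheapest tour found.

Take $\theta_0$ as in Lemma~\ref{lem:shift} and $x$ as in Lemma~\ref{lem:ellipsoid}. Then
\[
c(H'_x)+88\,c(H_x)\le\bigl(\tfrac43+132.002\bigr)\OPT+17.88\,\sigma^*
\le\bigl(\tfrac43+132.002\bigr)\OPT+314\,(\OPT-\MST).
\]
Moreover, $c(H_0)\le\frac32\OPT-(\OPT-\MST)$. So the output costs at most
\[
\frac{c(H'_x)+88\,c(H_x)+314\,c(H_0)}{403}\le\frac{\frac43+132.002+471}{403}\,\OPT
<1.499592\,\OPT.
\]
The result for the $s$-$t$-path TSP follows from Theorem~\ref{thm:tvz}, whose reduction is
deterministic.
\end{proof}

\section{Computing a Tour from a Grouping}\label{sec:dp}

We now prove Lemma~\ref{lem:dp}. By Lemma~\ref{lem:cover} it suffices to find $S$ and $F$ as in
that lemma with
\begin{equation}\label{eq:goal}
2c(S)+c(F)\le2\,\OPT+2\hat c(O\cap Z)+3.04\,\sigma^*.
\end{equation}
As in the dynamic programs of \citet{TV19}, \citet{Zen19}, and \citet{TVZ22}, we guess how $O$
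behaves on cuts that it crosses only a few times. Where too many such cuts meet, the pieces buy
their connections independently. For this we adapt the classical device of paying separately for
the two halves of an edge that covers a path in a rooted tree (cf.\ \citet{FJ81}).

\subsection{The Dynamic Program}

We identify a group with the set of its cities. The singletons, groups, and clusters form a
laminar family $\Lscr$.

Choose a root city and build a spanning tree $Y$ from the top level down. When a cluster $W$ is
processed, we already know the city at which $Y$ enters $W$ from the root. Take a depth-first
search tree on the groups of $W$, starting from the group of that city, and a spanning tree on the
parts of each group, all with edges of $E_W$. The tree $Y$ has the following properties. It has
$m_W-1$ edges in each $E_W$. Every $A\in\Lscr$ induces a subtree $Y[A]$. Finally, since depth-first
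search leaves no cross edges:
\begin{equation}\label{eq:dfs}
\text{every edge of $Z$ joins two groups of which one is an ancestor of the other in $Y$.}
\end{equation}

Let $q:=200k$. A \emph{link} is a pair of cities, regarded as an additional edge of cost zero.
A \emph{state} $(A,L)$ consists of a set $A\in\Lscr$ and a multiset $L$ of at most $q$ links
within $A$. A \emph{solution} of this state is a spanning tree $S$ of $A$ and a multiset $F$ of
edges in $E[A]$ such that every edge of $S$ lies on a circuit of $S+F+L$. Its \emph{value} is
$2c(S)+c(F)$. We process the states in order of increasing $|A|$. For singletons we store the
empty solution. For all other states we store the best solution found by the following two steps.
The output is the solution stored for $(V,\emptyset)$.

\medskip\noindent
{\bf Group step.} This applies if $A$ is a group with parts $A_1,\dots,A_j$, where $j\ge2$.
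Enumerate all choices of states $(A_1,L_1),\dots,(A_j,L_j)$, of a spanning tree $S_0$ on the parts,
and of a set $F_0$ of at most $q$ edges between the parts. Add $S_0$ and $F_0$ to the union of the
stored solutions, and check whether the result is a solution of $(A,L)$.

\medskip\noindent
{\bf Tree step.} This applies to every state with $|A|\ge2$. A \emph{branch} consists of a city
of $A$, its \emph{top}, and all descendants of this city in $Y[A]$. An \emph{exit} of a branch
$D\ne A$ is an element of $E[A]+L$ with exactly one end in $D$. From the leaves up, we compute a
\emph{partial solution} for every branch $D$ and exit $f$. The branch $A$ is treated last, with
all references to $f$ omitted. We enumerate all choices of
\begin{itemize}
\item a state $(B,L')$ such that $B\subseteq D$, $B\ne A$, and $B$ contains the top of $D$; then
$D\setminus B$ splits into branches $D_1,\dots,D_j$ that hang from $B$;
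\item exits for at most $q+1$ of the branches $D_i$, called the \emph{named} exits,
\end{itemize}
such that $f$ has an end in $B$ or is named. Every other $D_i$ gets the exit whose partial solution
has least value. We take the union of the stored solution of $(B,L')$ and the partial solutions
of the $D_i$, and extend it as follows.
\begin{enumerate}
\item Add to $S$ the edges of $Y$ that join the $D_i$ to $B$.
\item If $f$ has an end in $B$ and is not a link, add it to $F$.
\item For each link of $L'$, find a shortest path between its ends in $E[A]+L$, where the edges of
$Y[A]\setminus Y[B]$, the links of $L$, the exit $f$, and the named exits are free. Add the
non-free edges of this path to $F$.
\end{enumerate}
We keep a choice of least value. There is always a choice, because $B$ may be a singleton.

\medskip
As $k$ and $q$ are constants, both steps take polynomial time.

\begin{lemma}
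The tree step produces a solution of $(A,L)$.
\end{lemma}

\begin{proof}
The sets $B$ used in the result partition $A$, and $S$ arises from $Y[A]$ by replacing each $Y[B]$
by another spanning tree $S_B$ of $B$. Every exit used is a link or is added to $F$. The edge of
$Y$ above a used branch therefore lies on a circuit with the exit of that branch.

An edge of $S_B$ lies on a circuit formed with the stored solution and the links $L'$. Replace each
of these links by its shortest path. On these paths, replace every free edge of $Y[B']$, for any
other used set $B'$, by a path in $S_{B'}$. We obtain a closed walk in $S+F+L$ that uses the given
edge of $S$ exactly once. So this edge lies on a circuit.
\end{proof}

\subsection{Comparison with an Optimum Tour}

From now on, excesses refer to $x=\chi^O$. Call $A\in\Lscr$ \emph{good} if
$|O\cap\delta(A)|\le q$. The singletons and $V$ are good. Call a group \emph{light} if
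$\sum_p|O\cap\delta(p)|\le q$, where $p$ ranges over its parts, and \emph{heavy} otherwise.
A light group and its parts are good. As $q=200k$, every heavy group satisfies
\begin{equation}\label{eq:heavy}
\sum_p|O\cap\delta(p)|\le\tfrac{100}{99}\sum_p\ex(p).
\end{equation}

For a good set $A$ with $|A|\ge2$, replace each excursion of $O$ out of $A$ by a link. This gives
a multiset $L_A$ of at most $q/2$ links and a Hamiltonian circuit $O_A=(O\cap E[A])+L_A$ on $A$.
For singletons let $L_A=\emptyset$. If $B\subsetneq A$ is also good, then the links of $L_B$
correspond to edge-disjoint subpaths of $O_A$. These have no inner vertex in $B$ and no edge of
$O\cap E[B]$.

For each state $(A,L_A)$ we exhibit choices that the algorithm considers and that use only states
of the form $(B,L_B)$. Every edge of $O$ is accounted for at the smallest good set containing
both its ends.

\medskip\noindent
{\bf Case 1:} $A$ is a light group of a cluster $W$ and has at least two parts.

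We use the group step. Let $O_0$ be the set of edges of $O$ between the parts of $A$. Take a
maximal subset of $O_0\cap E_W$ that forms a forest on the parts, and extend it by edges of $E_W$
to a spanning tree $S_0$ on the parts. Let $F_0:=O_0\setminus S_0$.

This choice passes the check. The fundamental cut of an edge of $S_0$ splits no part and is crossed
at least twice by $O_A$. For a tree edge inside a part $B$, replace the links of $L_B$ by their
subpaths of $O_A$, and traverse the other parts along their stored trees.

Only few edges of $O_0\cap E_W$ miss $S_0$. Indeed, $O\cap E[A]$ is a forest unless $A=V$, and $O$
induces $1+\frac12\ex(p)$ paths in a part $p$. So contracting $p$ raises the cyclomatic number by
at most $\frac12\ex(p)$. Hence
\begin{equation}\label{eq:light}
|F_0\cap E_W|\le\tfrac12\sum_{p}\ex(p),\qquad\text{plus $1$ if $A=V$},
\end{equation}
where $p$ ranges over the parts of $A$.

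\medskip\noindent
{\bf Case 2:} $A$ is any other good set with $|A|\ge2$.

We use the tree step. Call the maximal good proper subsets of $A$ \emph{pieces}. They partition
$A$, and contracting them turns $Y[A]$ into a rooted tree. The \emph{apex} of an element of $O_A$
between two pieces is their lowest common ancestor in this tree. Order these elements by
non-decreasing depth of the apex.

For each piece $B$, let $D$ be the branch with the same top as $B$. For $D$ we choose the state
$(B,L_B)$, and as its exit the first element of $O_A$ that leaves $D$. Let $D_i$ be a branch hanging
from $B$. An element that leaves $D_i$ also leaves $D$ if and only if its apex is above $B$. This
has two consequences. If the exit of $D$ has its end in $D_i$, then it is also the exit of $D_i$,
and we name it. And if any element of $O_A$ joins $D_i$ to $A\setminus D$, then so does the exit
of $D_i$.

Now consider a link of $L_B$ and its subpath of $O_A$. The sets $D_i$ and $A\setminus D$ are
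connected by free edges, so we may contract them. Shorten the subpath so that it visits
$A\setminus D$ at most once. Then at most two of its elements join some $D_i$ to $A\setminus D$.
Replace them by the exits of these branches, and name those exits. In total we name at most
$2|L_B|+1\le q+1$ exits. Every non-free edge left on these walks has an end in $B$ or has apex $B$,
and it occurs only once. The algorithm's choice of the unnamed exits and of the shortest paths can
only be better than ours.

So an edge of $O$ between two pieces is added to $F$ at most once at each of these pieces and at
most once at its apex. This makes at most three copies, and at most two if one of the pieces is an
ancestor of the other. If an edge of $Z$ joins two light groups, then these groups are its pieces,
because every larger set of $\Lscr$ that contains one of them contains the whole cluster.
By \eqref{eq:dfs}, such an edge is added at most twice.

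\medskip
Combine these choices recursively, starting from $(V,\emptyset)$. The tree edges form a spanning
tree $S^*$ with $m_W-1$ edges in each $E_W$, so $\hat c(S^*)=M$. Let $O'$ be the set of edges of
$O$ that do not belong to a tree $S_0$ of Case~1. Only edges $f\in O'$ are added to $F$; let
$n_f\le3$ be the number of copies. We have
\[
c(S^*)=M-r(S^*)\le\hat c(O)-r(O\setminus O')=\OPT+r(O').
\]
So the value stored for $(V,\emptyset)$ is at most
\[
2c(S^*)+\sum_{f\in O'}n_fc(f)\ \le\ 2\,\OPT+\sum_{f\in O'}\max\{2,n_f\}\,\hat c(f).
\]
We split the last sum. An irregular edge $f$ contributes at most $3\hat c(f)$. An edge of $E_W$
inside a light group contributes $2\theta_W$, and such edges are counted by \eqref{eq:light}.
For each $f\in O\cap Z$ we set aside $2\hat c(f)$. What is left comes from edges of $E_W$ at heavy
groups, and amounts to at most $\frac32\theta_W$ for each end in a heavy group. By
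\eqref{eq:heavy} and $\frac32\cdot\frac{100}{99}<1.52$, the sum is at most
\[
2\hat c(O\cap Z)+3\hat c(O\cap I)+1.52\sum_W\theta_W\ex_W+2\theta_V
\ \le\ 2\hat c(O\cap Z)+3.04\,\sigma^*,
\]
where we used \eqref{eq:ex}. This proves \eqref{eq:goal} and hence Lemma~\ref{lem:dp}.

\section{Conclusion}

The gain over Christofides' ratio is $\frac1{2500}$. More careful accounting in
Lemmas~\ref{lem:move} and~\ref{lem:partition} should increase it somewhat. A much larger gain would
need a new idea, because the levels must be narrow for the moves to pay off, and narrow levels
magnify the slack.

Two limitations should be noted. The running time is polynomial, but the exponent is enormous.
And Lemma~\ref{lem:dp} compares with an optimum tour, so we obtain no new bound on the integrality
ratio of the subtour LP. Theorem~\ref{thm:structure}, however, holds for every point of $P$. A
version of Lemma~\ref{lem:dp} for fractional points, with any leading constant below $\frac32$ and
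any constants in the other two terms, would therefore carry the method over to the integrality
ratio.

\end{document}
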